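\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ku}{\mathrm{ku}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
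\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Seg}{Seg}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ann}{ann}

\begin{document}

\title{A Dold--Thom theorem for Hilbert schemes of points on singular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a connected quasi-projective complex scheme whose irreducible components have dimension at least two. It may be singular, reducible and non-reduced. We prove that the Hilbert schemes of $d$ points on $X$ satisfy homotopical stability as $d$ grows, and that their stable homotopy groups are the connective $K$-homology groups of $X$. The same holds for the Quot schemes of every coherent sheaf with full support.

In particular, the punctual Hilbert schemes of every singularity without components of dimension at most one converge to $BU$: unlike for curves, the limit does not see the singularity. The proof also gives a universal $p$-adic limit for the number of ideals of colength $d$ in a local ring with finite residue field.
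\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The Dold--Thom theorem~\cite{DT} says that the symmetric powers $\Sym^d X$ of a connected complex variety converge to a space whose homotopy groups are the reduced homology groups of $X$. The Hilbert scheme of points $\Hilb_d X\to\Sym^d X$ records in addition the scheme structure of colliding points. For a smooth projective surface, G\"ottsche's formula~\cite{Gottsche} shows that the Poincar\'e polynomials of $\Hilb_d X$ also converge. Their limit is
\begin{equation}\label{eq:series}
\prod_{\substack{i,j\geq 0\\ i+2j>0}}\bigl(1-(-t)^{i+2j}\bigr)^{-(-1)^i b_i(X)}.
\end{equation}
This is the Poincar\'e series of a component of the infinite loop space $\Omega^\infty(X_+\wedge\ku)$, where $\ku$ is the connective complex $K$-theory spectrum.

G\"ottsche's computation uses the smoothness of $\Hilb_d X$ and the cell decomposition of the punctual Hilbert scheme of the plane~\cite{ES}. Both are lost when $X$ is singular. Already for normal surfaces the Hilbert scheme can be reducible, see~\cite{GL} and~\cite[\S2.2]{JelProblems}. The punctual Hilbert scheme $\Hilb_d(X,x)$, which parameterizes subschemes supported at $x$, can contain the geometry of any projective variety, see Example~\ref{ex:cone}.

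We show that none of this affects the stable topology. Below, schemes are identified with their spaces of complex points. For a coherent sheaf $E$ we write $\Quot_d(E)$ for the scheme of quotients of $E$ of length $d$, so that $\Hilb_d X=\Quot_d(\cO_X)$. For connected $X$ we write $\Omega^\infty_d(X_+\wedge\ku)$ for the component indexed by $d\in\ku_0(X)=\ZZ$. A map is \emph{$n$-connected} if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

\begin{theorem}[stable homotopy type]\label{thm:main}
Let $X$ be a connected quasi-projective scheme over $\CC$ all of whose irreducible components have dimension at least two. Let $E$ be a coherent sheaf with support $X$. Then there are maps
\[
\kappa_d\colon \Quot_d(E)\to\Omega^\infty_d(X_+\wedge\ku)
\]
such that, for each $n$, the map $\kappa_d$ is $n$-connected for all $d\gg0$. In particular, for each $i\geq1$ we have
\[
\pi_i(\Hilb_d X)\simeq\ku_i(X)\qquad\text{for all } d\gg0.
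\]
\end{theorem}

The point of Theorem~\ref{thm:main} is that nothing is assumed about the singularities of $X$ or of $E$. The limit depends only on the homotopy type of $X$.

\begin{corollary}\label{cor:betti}
For $X$ and $E$ as in Theorem~\ref{thm:main} and for each $i$, the group $H_i(\Quot_d(E),\ZZ)$ is independent of $d\gg0$. The Poincar\'e polynomials of $\Quot_d(E)$ converge coefficientwise to~\eqref{eq:series}.
\end{corollary}
\begin{proof}
The components of $\Omega^\infty(X_+\wedge\ku)$ are homotopy equivalent. The rational cohomology of each is the free graded-commutative algebra on the dual of its rational homotopy groups, and $\ku_i(X)\otimes\QQ=\bigoplus_{j\geq0}H_{i-2j}(X,\QQ)$.
\end{proof}

There is a local counterpart of Theorem~\ref{thm:main}.

\begin{theorem}[punctual case]\label{thm:punctual}
Let $x$ be a point of a finite type $\CC$-scheme $X$. Assume that all irreducible components of $X$ through $x$ have dimension at least two. Then, for each $n$, the map $\Hilb_d(X,x)\to BU$ classifying the tautological bundle is $n$-connected for all $d\gg0$.
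\end{theorem}

Curves behave in the opposite way. For a smooth curve we have $\Hilb_d X=\Sym^d X$, so the limit is given by ordinary homology. The reduced punctual Hilbert schemes of a unibranch curve singularity stabilize to a projective variety which depends on the singularity~\cite{PS}. For planar singularities, the Euler characteristics of punctual Hilbert schemes compute a specialization of the HOMFLY polynomial of the link~\cite{OS,Maulik}. In higher dimension the singularity is visible only outside the stable range.

\begin{example}\label{ex:cone}
Let $Z\subset\mathbb{P}^{e-1}$ be a projective variety of positive dimension whose ideal is generated by quadrics, and let $X\subset\mathbb{A}^e$ be its cone. Then $\Hilb_3(X,0)$ is the disjoint union of the Grassmannian $\Gr(2,e)$ and an $\mathbb{A}^{e-1}$-bundle over $Z$, the curvilinear locus. Nevertheless, both $\Hilb_d(X,0)$ and $\Hilb_d X$ converge to $BU$, whatever $Z$ is.
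\end{example}

The local part of our argument is commutative algebra and does not require a ground field. Replacing cohomology by counting, we obtain the following result.

\begin{theorem}[counting ideals]\label{thm:count}
Let $R$ be a Noetherian local ring whose residue field $\FF_q$ is finite of characteristic $p$. Assume that all irreducible components of $\Spec\widehat R$ have dimension at least two. Let $a_d(R)$ be the number of ideals of index $q^d$ in $R$. Then
\[
\lim_{d\to\infty}a_d(R)=\prod_{j\geq1}\frac{1}{1-q^j}\qquad\text{in }\ZZ_p.
\]
\end{theorem}

For regular rings of dimension two this follows from Lustig's formula for the ideal zeta function~\cite{Lustig}. Theorem~\ref{thm:count} applies equally to singular rings, including those of mixed characteristic. The assumption is needed for every component: the conclusion fails for the union of a plane and a line, see Example~\ref{ex:planeline}.

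\medskip
We now outline the proof of Theorem~\ref{thm:main}. For $m\gg d$ the scheme $\Quot_d(E\oplus\cO_X^m)$ is a good approximation to Segal's configuration space model of $K$-homology~\cite{Segal77}. Scaling the second summand gives a $\mathbb{G}_m$-action on this singular scheme, and $\Quot_d(E)$ is the closed stratum of its Bia{\l}ynicki-Birula decomposition. The other strata are fibered in the spaces
\[
W_d(E,N)=\{(K,\varphi)\ |\ K\subset E\text{ has colength }d,\ \varphi\in\Hom(K,N)\},
\]
where $N\neq0$ has finite length. It is enough to show that the compactly supported cohomology of these spaces vanishes in low degrees. An induction on the cohomological degree reduces this to the punctual case.

If $K$ needs many generators, then $\Hom(K,N)$ is a large vector space, and such $K$ contribute only in high degrees. The difficulty is that submodules with few generators exist in arbitrarily large colength. On a singular scheme they cannot be moved away by coordinate changes. Instead, we restrict $E$ to a curve with many branches. A second decomposition into affine spaces shows that, in low degrees, only those $K$ matter which vanish to high order on one of the branches. We then repeat this with new curves. After enough steps the remaining $K$ have many generators.

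The closest earlier results known to us are the following. Besides G\"ottsche's theorem, there is the theorem of Hoyois, Jelisiejew, Nardin, Totaro and Yakerson~\cite{HJNTY} that $\Hilb_d\mathbb{A}^n$ approximates $BU(d-1)$. There the limit is taken in the other variable: the range grows with $n-d$. Totaro~\cite{Totaro} used torus actions to compare $\Hilb_d\mathbb{A}^n$ with its punctual part. For singular surfaces, Gyenge, N\'emethi and Szendr\H{o}i~\cite{GNS} studied the Euler characteristics of Hilbert schemes of simple singularities. The decomposition of a Quot scheme attached to a direct sum is an instance of the construction of~\cite{BB}, and for curves it goes back to Bifet~\cite{Bifet}. The idea of discarding loci swept out by affine spaces appears in Horrocks' work on fundamental groups of Hilbert schemes~\cite{Horrocks}. The new ingredient is the punctual vanishing theorem for arbitrary singularities, Theorem~\ref{thm:vanishing}. We do not obtain an explicit stable range, because Proposition~\ref{prop:uniform} uses a compactness argument.

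The paper is organized as follows. Section~\ref{sec:prelim} collects the topological tools and the decomposition of Quot schemes. Section~\ref{sec:branches} contains the commutative algebra, and Section~\ref{sec:vanishing} derives the punctual vanishing theorem from it. In Section~\ref{sec:segal} we compare Quot schemes of large rank with Segal's spaces. Theorems~\ref{thm:main} and~\ref{thm:punctual} are proved in Section~\ref{sec:global}, and Theorem~\ref{thm:count} in Section~\ref{sec:count}.

\section{Preliminaries}\label{sec:prelim}

We write $\ell$ for length and $\mu$ for the minimal number of generators. Apart from explicit colimits and infinite loop spaces, all spaces are locally compact semialgebraic sets. In particular they are locally contractible, and compact pairs can be triangulated~\cite[Chapter~9]{BCR}. Local systems have arbitrary abelian groups as stalks.

\begin{definition}
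Let $\cL$ be a local system on a space $Z$. A locally closed subspace $Z'\subset Z$ is \emph{$n$-negligible} for $\cL$ if $H^j_c(Z',\cL)=0$ for all $j<n$.
\end{definition}

For every local system, $\RR^n$ is $n$-negligible, and a closed half-space is $n$-negligible for all $n$.

\begin{lemma}\label{lem:negligible}
Fix a local system $\cL$ on $Z$.
\begin{enumerate}
\item\label{it:les} Let $Z'\subset Z$ be closed. If $Z'$ and $Z\setminus Z'$ are $n$-negligible, so is $Z$. If $Z$ is $n$-negligible and $Z\setminus Z'$ is $(n+1)$-negligible, then $Z'$ is $n$-negligible.
\item\label{it:levels} If all level sets of a bounded semicontinuous function $Z\to\ZZ$ are $n$-negligible, so is $Z$.
\item\label{it:mv} Let $Z$ be the union of finitely many closed subsets $Z_i$. If $\bigcap_{i\in T}Z_i$ is $n$-negligible for every non-empty set $T$ of indices, so is $Z$.
\item\label{it:leray} If all fibers of a continuous map $f\colon Z\to B$ are $n$-negligible, so is $Z$. If moreover the sheaves $R^jf_!\cL$ are local systems and $B$ is $m$-negligible for each of them, then $Z$ is $(m+n)$-negligible.
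\end{enumerate}
\end{lemma}
\begin{proof}
Parts \eqref{it:les} and \eqref{it:levels} follow from the long exact sequence of a closed subset. Part \eqref{it:mv} follows from the Mayer--Vietoris spectral sequence of a finite closed cover. Part \eqref{it:leray} follows from the Leray spectral sequence and the formula $(R^jf_!\cL)_b=H^j_c(f^{-1}(b),\cL)$, see~\cite[Chapter~II]{KS}.
\end{proof}

\begin{lemma}\label{lem:whitehead}
Let $B\subset A$ be compact connected spaces such that $\pi_1B\to\pi_1A$ is bijective. If $A\setminus B$ is $(n+1)$-negligible for every local system on $A$, then the inclusion is $n$-connected.
\end{lemma}
\begin{proof}
Let $M=H_k(\widetilde A,\widetilde B)$ be the first non-zero relative homology group of the universal covers, if there is one. Then $H^k_c(A\setminus B,M)=H^k(A,B;M)=\Hom_{\pi_1A}(M,M)$ is non-zero, so $k>n$. Now apply the relative Hurewicz theorem.
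\end{proof}

Let $F$ be a coherent sheaf on a quasi-projective $\CC$-scheme $X$. We denote by $Q_d(F)$ the space of complex points of $\Quot_d(F)$, viewed as subsheaves $K\subset F$ with $\ell(F/K)=d$. The support of $F/K$, counted with multiplicities, defines a proper map $\rho\colon Q_d(F)\to\Sym^dX$, see~\cite[\S6]{Grothendieck}. For a locally closed semialgebraic subset $U\subset X$ we put
\[
Q_d(F,U)=\rho^{-1}(\Sym^dU).
\]
A subspace of $Q_d(F,U)$ is called \emph{$n$-negligible}, without mention of $\cL$, if it is $n$-negligible for all local systems pulled back from $\Sym^dU$.

We use the same notation in the \emph{punctual setting}, where $F$ is a finitely generated module over a completed local ring $\widehat\cO_{X,x}$. Then $Q_d(F)$ is the projective variety of submodules of colength $d$, and the pulled back local systems are the constant ones. The fiber of $\rho$ over $\sum d_jx_j$ is $\prod_jQ_{d_j}(\widehat F_{x_j})$.

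Let $F'\subset F$ be a subsheaf or a submodule, and let $F''=F/F'$. For $K\subset F$ we put
\[
K'=K\cap F',\qquad K''=(K+F')/F'\subset F'',\qquad \gr K=(K',K'').
\]

\begin{proposition}[strata of a Quot scheme]\label{prop:strata}
In both the global and the punctual setting, the following hold.
\begin{enumerate}
\item\label{it:semicont} The function $K\mapsto\ell(F'/K')$ on $Q_d(F)$ is lower semicontinuous, and $\gr$ is continuous on each of its level sets.
\item\label{it:torsor} Every non-empty fiber of $\gr$ is an affine space, a torsor under $\Hom(K'',F'/K')$.
\item\label{it:saturated} Let $Z\subset Q_d(F)$ be a locally closed union of fibers of $\gr$, each of dimension at least $r$. Then $Z$ is $2r$-negligible for every local system on $Z$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\mathcal M$ be the universal quotient and $\mathcal M'\subset\mathcal M$ the image of $F'$. The sheaf $\mathcal M/\mathcal M'$ is finite over $Q_d(F)$ and its fiber at $K$ is $F''/K''$. Hence the length of this fiber is upper semicontinuous. Over a reduced level set the cokernel of $F'\to\mathcal M$ is flat, so the image is flat too. These two sheaves define a morphism to a product of Quot schemes of $F'$ and $F''$. This proves~\eqref{it:semicont}.

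Let $\widetilde F\subset F$ be the preimage of $K''$. The subobjects $K$ with given $\gr K$ correspond to the splittings of
\[
0\to F'/K'\to\widetilde F/K'\to K''\to0,
\]
and this remains true in families. This proves~\eqref{it:torsor}. Part~\eqref{it:saturated} follows from Lemma~\ref{lem:negligible}\eqref{it:levels} and~\eqref{it:leray}.
\end{proof}

For $F=F'\oplus F''$, the level sets are the Bia{\l}ynicki-Birula strata of the action which scales $F'$, and $\gr$ is the limit map. As a statement about sets, the description of fibers as torsors holds for modules over any ring.

\begin{definition}\label{def:W}
Let $N$ have finite length. We denote by $W_d(E,N)\subset Q_{d+\ell(N)}(E\oplus N)$ the open set of subobjects which meet $N$ in zero. These are the graphs of pairs $(K,\varphi)$, where $K\in Q_d(E)$ and $\varphi\in\Hom(K,N)$.
\end{definition}

The projection $(K,\varphi)\mapsto K$ is the map $\gr$ for $N\subset E\oplus N$. So it is continuous, with fibers $\Hom(K,N)$.

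\begin{proposition}[fundamental groups]\label{prop:pi1}
Assume that $X$ has no isolated points and that $F$ has support $X$. Then the fibers of $\rho\colon Q_d(F)\to\Sym^dX$ are connected and simply connected. For every compact connected semialgebraic $Y\subset X$, the space $Q_d(F,Y)$ is connected and $\rho$ induces $\pi_1Q_d(F,Y)\simeq\pi_1\Sym^dY$.
\end{proposition}
\begin{proof}
We first show by induction on $d$ that $Q=Q_d(F)$ is connected and simply connected in the punctual setting, for every module $F$ of infinite length. The case $d=0$ is trivial. If $0<d\leq\mu(F)$, let $Q'=\{K\supset\mm F\}$, which is a Grassmannian. If $d>\mu(F)$, let $Q'=\{K\subset\mm F\}=Q_{d-\mu(F)}(\mm F)$. In both cases $Q'$ is closed in $Q$, connected and simply connected.

Take $F'=\mm F$. The complement $Q\setminus Q'$ consists of those $K$ with $K''\neq0$ and $F'/K'\neq0$. For such $K$ we have $\Hom(K'',F'/K')\neq0$. By Proposition~\ref{prop:strata}, the complement is $2$-negligible for every local system $\cL$ on $Q$. Hence $H^0(Q,\cL)\to H^0(Q',\cL)$ is bijective. For constant $\cL$ this shows that $Q$ is connected. For the permutation module on the cosets of the image of $\pi_1Q'$, it shows that $\pi_1Q'\to\pi_1Q$ is onto. So $Q$ is simply connected.

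The last claim follows from Smale's theorem~\cite{Smale}: a proper surjection of connected polyhedra whose fibers are connected, simply connected polyhedra is bijective on $\pi_1$.
\end{proof}

\section{Branches of a singularity}\label{sec:branches}

In this section $(R,\mm)$ is a complete Noetherian local ring with nilradical $\nn$. We assume that all irreducible components of $\Spec R$ have dimension at least two. We fix a finitely generated module $E$ with support $\Spec R$, and integers $e$, $\nu$ such that $\mu(\mm)\leq e$ and $\nn^\nu=0$. We also fix an integer $r\geq1$ and put
\begin{equation}\label{eq:constants}
s=r^2+1,\qquad c=r\binom{e+\nu r^2}{e},\qquad h=c+r.
\end{equation}

The first lemma is our source of large affine spaces.

\begin{lemma}\label{lem:hom}
Let $L$ be a finitely generated module with $\ann L\subset\mm^s+\nn$. Let $M$ be a module of finite length with $\ell(M)>c$. Then $\ell(\Hom(L,M))\geq r$.
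\end{lemma}
\begin{proof}
Let $P$ be the Matlis dual of $M$. Then $\Hom(L,M)$ is the Matlis dual of $L\otimes P$. Suppose that $\ell(L\otimes P)<r$. Then $\mm^r$ kills $L\otimes P$. Since $L$ and $P$ are non-zero, both $b=\mu(L)$ and $\mu(P)$ are less than $r$. Write $L$ as the cokernel of a matrix $A$ with $b$ rows. Let $I_j$ be the ideal of its $j\times j$ minors, with $I_0=R$. We claim that
\begin{equation}\label{eq:minors}
\mm^rI_jP\subset I_{j+1}P\qquad\text{for }0\leq j<b.
\end{equation}
Let $\Delta$ be a $j\times j$ minor, and choose a row $i$ which it does not use. Border the submatrix of $\Delta$ by row $i$ and by a variable column, and take the determinant. This defines a linear form $f\colon R^b\to R$. It sends the $i$-th basis vector $\varepsilon_i$ to $\pm\Delta$, and it sends every column of $A$ into $I_{j+1}$. For $u\in\mm^r$ and $p\in P$, the element $u\varepsilon_i\otimes p$ lies in the image of $A\otimes P$. Applying $f\otimes P$ gives $u\Delta p\in I_{j+1}P$, which is~\eqref{eq:minors}.

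As $I_b\subset\ann L$, we deduce that $\mm^{r^2}P\subset\mm^{r^2+1}P+\nn P$. Nakayama's lemma gives $\mm^{r^2}P\subset\nn P$, hence $\mm^{\nu r^2}P=0$. Therefore $\ell(M)=\ell(P)\leq r\,\ell(R/\mm^{\nu r^2})\leq c$, a contradiction.
\end{proof}

A \emph{branch} of $(R,E)$ consists of a discrete valuation ring $O$, a finite local homomorphism $\gamma\colon R\to O$, and an $R$-linear map $\lambda\colon E\to O$. Let $(O_i,\gamma_i,\lambda_i)_{i\in I}$ be a finite family of branches. For $S\subset I$ we put $O_S=\prod_{i\in S}O_i$, and we write $\gamma_S\colon R\to O_S$ and $\lambda_S\colon E\to O_S$ for the induced maps. The letter $t$ denotes a tuple of uniformizers. Lengths are always taken over $R$.

\begin{definition}\label{def:test}
A \emph{test system of level $a\geq1$} is a finite family of branches, together with a partition $I=I_0\sqcup\dots\sqcup I_h$ into \emph{blocks}, such that
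\begin{enumerate}
\item[(T1)] the images of $\gamma_I$ and of $\lambda_I$ both contain $t^aO_I$;
\item[(T2)] for every block $J$ we have $\ker\gamma_J\subset\mm^s+\nn$.
\end{enumerate}
Its \emph{size} is $D=c+3a\,\ell(O_I/tO_I)$.
\end{definition}

The next proposition is where the assumption on dimensions is used.

\begin{proposition}\label{prop:exist}
A test system exists. If $R$ is a $\CC$-algebra with residue field $\CC$, we may take $O_i=\CC[[t]]$ for all $i$.
\end{proposition}
\begin{proof}
Let $\Pi$ be the set of primes $\pp$ with $\dim R/\pp=1$. It is the set of closed points of the Jacobson scheme $\Spec R\setminus\{\mm\}$. By assumption, $\Pi$ contains no minimal prime. Thus, for every finite $\Pi_0\subset\Pi$, the primes in $\Pi\setminus\Pi_0$ have intersection $\nn$.

We claim that finitely many of them have intersection inside $\mm^s+\nn$. Let $\mathcal A$ be the set of finite intersections of primes from $\Pi\setminus\Pi_0$. The ring $R/\mm^j$ is Artinian, so we can choose $\mathfrak a_1\supset\mathfrak a_2\supset\dots$ in $\mathcal A$ such that $\mathfrak a_j\subset\mathfrak a+\mm^j$ for all $\mathfrak a\in\mathcal A$. Then $\bigcap_j\mathfrak a_j=\nn$ by Krull's intersection theorem. Chevalley's lemma~\cite[Lemma~7]{Chevalley} says that in a complete local ring, a decreasing sequence of ideals with zero intersection eventually enters any given power of the maximal ideal. Applied to $R/\nn$, it proves the claim.

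Using the claim repeatedly, choose disjoint finite sets $I_0,\dots,I_h\subset\Pi$, each with intersection inside $\mm^s+\nn$. For $\pp\in I=\bigcup I_k$, let $O_\pp$ be the normalization of the complete domain $R/\pp$. It is a complete discrete valuation ring, finite over $R$, and it is $\CC[[t]]$ in the complex case. Since $\pp$ lies in the support of $E$, there is a non-zero map $\lambda_\pp\colon E\to O_\pp$. Condition~(T2) holds by construction. The maps $\gamma_I$ and $\lambda_I$ become surjective after localizing at any prime other than $\mm$. Hence their cokernels have finite length, and~(T1) holds for $a\gg0$.
\end{proof}

Fix a test system of level $a$ and size $D$. For a subset $S\subset I$ and a block $J$ define
\[
E_S=\lambda_S^{-1}(t^aO_S),\qquad E_{S,J}=E_S\cap\ker\lambda_J.
\]
Thus $E_S$ consists of the elements which vanish to order at least $a$ on the branches from $S$. The module $E_{S,J}$ depends only on $J$ and $S\setminus J$. For a submodule $K\subset E_S$ of finite colength we put
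\[
\delta_{S,J}(K)=\ell\bigl(E_{S,J}/(K\cap E_{S,J})\bigr).
\]

\begin{lemma}\label{lem:three}
Let $K\subset E_S$ have finite colength and let $J$ be a block.
\begin{enumerate}
\item\label{it:ann} We have $\ann\lambda_J(K)\subset\mm^s+\nn$.
\item\label{it:deep} If $\delta_{S,J}(K)\leq c$ and $\ell(E/K)>D$, then $K\subset E_{S\cup\{i\}}$ for some $i\in J$.
\item\label{it:gens} If $\delta_{S,J}(K)\leq c$ and $|S\setminus J|\geq h$, then $\mu(K)\geq r$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~(T1), the module $\lambda_J(K)$ has finite colength in $O_J$. So its annihilator is $\ker\gamma_J$, and~\eqref{it:ann} follows from~(T2).

For~\eqref{it:deep}, suppose that for each $i\in J$ some element of $\lambda_i(K)$ has valuation less than $a$. By~(T1), the image of $\gamma_J$ contains $t^aO_i$, placed in the $i$-th coordinate. Multiplying, we get $\lambda_J(K)\supset t^{2a}O_J$. Hence
\[
\ell(E/K)=\ell(E/E_S)+\delta_{S,J}(K)+\ell\bigl(\lambda_J(E_S)/\lambda_J(K)\bigr)
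\leq\ell(O_I/t^aO_I)+c+\ell(O_I/t^{2a}O_I)=D.
\]

For~\eqref{it:gens}, put $S'=S\setminus J$ and $V=t^aO_{S'}/t^{a+1}O_{S'}$. The module $V$ is killed by $\mm$ and has length at least $h$. The map $\lambda_{S'}$ induces $E_S\to V$, and by~(T1) its restriction to $E_{S,J}$ is onto. Thus the image of $K$ in $V$ has colength at most $c$. So it has length at least $h-c=r$, and it is a quotient of $K/\mm K$.
\end{proof}

Now fix a module $N\neq0$ of finite length and an integer $d>D$. Let $W$ be the set of pairs $(K,\varphi)$, where $K\subset E$ has colength $d$ and $\varphi\in\Hom(K,N)$. We identify such a pair with its graph in $E\oplus N$. Define
\[
W_S=\{(K,\varphi)\in W\ |\ K\subset E_S\},\qquad
Z_{S,J}=\{(K,\varphi)\in W_S\ |\ \delta_{S,J}(K)\leq c\}.
\]

\begin{proposition}\label{prop:structure}
For every $S\subset I$ and every block $J$ the following hold.
\begin{enumerate}
\item\label{it:A} The set $W_S\setminus Z_{S,J}$ is a union of fibers of the map $\gr$ attached to $E_{S,J}\oplus N\subset E_S\oplus N$. Each of these fibers is a torsor under a module of length at least $r$.
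\item\label{it:B} We have $Z_{S,J}=\bigcup_{i\in J}Z_{S\cup\{i\},J}$, and $\bigcap_{i\in T}Z_{S\cup\{i\},J}=Z_{S\cup T,J}$ for all non-empty $T\subset J$.
\item\label{it:C} The set $Z_{S,J}$ is a union of fibers of $(K,\varphi)\mapsto K$. If $|S\setminus J|\geq h$, each of these fibers is a module of length at least $r$.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $F=E_S\oplus N$ and $F'=E_{S,J}\oplus N$, so that $F''=\lambda_J(E_S)$. For a submodule $G\subset F$, the colength of $G$ and the condition $G\cap N=0$ depend only on $\gr G$. If $G$ is the graph of $(K,\varphi)$, then
\[
\ell(F'/G')=\delta_{S,J}(K)+\ell(N),\qquad G''=\lambda_J(K).
\]
Hence $W_S\setminus Z_{S,J}$ is a union of fibers of $\gr$, and $\ell(F'/G')>c$ on it. By Lemma~\ref{lem:three}\eqref{it:ann} and Lemma~\ref{lem:hom}, the module $\Hom(G'',F'/G')$ has length at least $r$. This proves~\eqref{it:A}.

For $T\subset J$ we have $E_{S\cup T,J}=E_{S,J}$, so $Z_{S\cup T,J}=Z_{S,J}\cap W_{S\cup T}$. Thus~\eqref{it:B} follows from Lemma~\ref{lem:three}\eqref{it:deep}. Finally, $N$ has non-zero socle, so $\ell(\Hom(K,N))\geq\mu(K)$. Thus~\eqref{it:C} follows from Lemma~\ref{lem:three}\eqref{it:gens}.
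\end{proof}

When $N$ is large, no branches are needed.

\begin{lemma}\label{lem:largeN}
If $\ell(N)>c$, then $\ell(\Hom(K,N))\geq r$ for every $K\subset E$ of finite colength.
\end{lemma}
\begin{proof}
The support of $K$ is $\Spec R$, so $\ann K\subset\nn$ and Lemma~\ref{lem:hom} applies.
\end{proof}

\section{The punctual vanishing theorem}\label{sec:vanishing}

\begin{assumption}\label{ass:global}
In Sections~\ref{sec:vanishing}--\ref{sec:global}, $X$ is a quasi-projective $\CC$-scheme whose irreducible components have dimension at least two, and $E$ is a coherent sheaf with support $X$.
\end{assumption}

Since $X$ is excellent, each pair $(\widehat\cO_{X,x},\widehat E_x)$ satisfies the assumptions of Section~\ref{sec:branches}, and the nilradical of $\widehat\cO_{X,x}$ is generated by that of $\cO_X$. So we can choose $e$ and $\nu$ independently of $x$. The numbers~\eqref{eq:constants} then depend only on $r$. We first show that the size of a test system can be bounded independently of $x$ as well.

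\begin{proposition}\label{prop:uniform}
For each $r$ there is an integer $D$ such that, for all $x\in X$, the pair $(\widehat\cO_{X,x},\widehat E_x)$ has a test system of size at most $D$.
\end{proposition}
\begin{proof}
Let $\mathbb V=\Spec_X\Sym E$ and write $R=\widehat\cO_{X,x}$. An arc $\Spec\CC[[t]]\to\mathbb V$ whose closed point lies over $x$ is the same as a local homomorphism $\gamma\colon R\to\CC[[t]]$ together with an $R$-linear map $\lambda\colon\widehat E_x\to\CC[[t]]$. Fix an integer $a\geq1$ and a finite set $I$ partitioned into $h+1$ blocks. Let $X_{a,I}$ be the set of points $x$ over which there is an $I$-tuple of arcs such that
\begin{enumerate}
\item[(T1$'$)] the images of $R$ and of $\widehat E_x$ in $O_I/t^{2a}O_I$ both contain $t^aO_I/t^{2a}O_I$;
\item[(T2$'$)] for every block $J$, the kernel of $R\to O_J/t^{2a}O_J$ lies in $\mm^s+\nn$.
\end{enumerate}

Such a tuple is a test system of level $a$. Indeed, (T2$'$) implies~(T2). By~(T1$'$) there is $u\in\mm$ with $\gamma_I(u)O_I=t^aO_I$. In particular $O_I$ is finite over the complete ring $R$. If $A$ is the image of $\gamma_I$ or of $\lambda_I$, then~(T1$'$) reads $t^aO_I\subset A+u\cdot t^aO_I$. Nakayama's lemma gives~(T1). Conversely, the test system of Proposition~\ref{prop:exist} satisfies~(T1$'$) for all $a\gg0$, and it satisfies~(T2$'$) for all $a\gg0$ by the Artin--Rees lemma. So the countably many sets $X_{a,I}$ cover $X$.

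Each $X_{a,I}$ is constructible. To see this, note that~(T1$'$) and~(T2$'$) depend only on the truncations of the arcs modulo $t^{2a}$. They are inclusions between kernels and images of linear maps defined on $R/\mm^b$ and $\widehat E_x/\mm^b\widehat E_x$, where $b=\max(2a,s)$. These vector spaces are the fibers of coherent sheaves of principal parts. Hence the two conditions define a constructible set of tuples of jets. By Greenberg's theorem~\cite{Greenberg}, see also~\cite[\S4]{DL}, the jets of $\mathbb V$ of a given order which lift to arcs form a constructible set. Projecting to $X$ proves the claim.

An irreducible complex variety is not a countable union of proper closed subsets. By Noetherian induction, every countable cover of $X$ by constructible sets therefore has a finite subcover. Let $D$ be the maximum of $c+3a|I|$ over such a subcover.
\end{proof}

\begin{theorem}[punctual vanishing]\label{thm:vanishing}
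For each $n$ there is an integer $D_n$ with the following property. Let $x\in X$, let $N\neq0$ be an $\widehat\cO_{X,x}$-module of finite length, and suppose that $d+\ell(N)>D_n$. Then $W_d(\widehat E_x,N)$ is $n$-negligible.
\end{theorem}
\begin{proof}
Choose $r$ with $2r\geq n+1$. Take $D$ from Proposition~\ref{prop:uniform} and put $D_n=D+c$. If $\ell(N)>c$, the claim follows from Lemma~\ref{lem:largeN} and Proposition~\ref{prop:strata}\eqref{it:saturated}. Otherwise $d>D$. Fix a test system at $x$ of size at most $D$ and use the notation of Proposition~\ref{prop:structure}, so that $W_\emptyset=W_d(\widehat E_x,N)$.

Each $W_S$ is closed in $W_\emptyset$, and $Z_{S,J}$ is closed in $W_S$ by Proposition~\ref{prop:strata}\eqref{it:semicont}. The complement $W_S\setminus Z_{S,J}$ is $2r$-negligible by Propositions~\ref{prop:structure}\eqref{it:A} and~\ref{prop:strata}\eqref{it:saturated}. Hence, by Lemma~\ref{lem:negligible}\eqref{it:les}, for all $S$ and $J$ we have
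\begin{equation}\label{eq:equivalence}
W_S\text{ is $n$-negligible}\iff Z_{S,J}\text{ is $n$-negligible}.
\end{equation}

We prove the following claim by descending induction on $k=h,\dots,0$: \emph{if $S\subset I_0\cup\dots\cup I_{k-1}$ and $|S|\geq k$, then $W_S$ is $n$-negligible.} Put $J=I_k$. By~\eqref{eq:equivalence} it is enough to treat $Z_{S,J}$.

If $k=h$, then $|S\setminus J|\geq h$. So $Z_{S,J}$ is $2r$-negligible by Propositions~\ref{prop:structure}\eqref{it:C} and~\ref{prop:strata}\eqref{it:saturated}. Let $k<h$. For every non-empty $T\subset J$, the space $W_{S\cup T}$ is $n$-negligible by induction. By~\eqref{eq:equivalence}, so is $Z_{S\cup T,J}$. According to Proposition~\ref{prop:structure}\eqref{it:B}, these spaces are the intersections of a finite closed cover of $Z_{S,J}$. Lemma~\ref{lem:negligible}\eqref{it:mv} proves the claim.

The theorem is the case $k=0$.
\end{proof}

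\section{Quot schemes of large rank and Segal's spaces}\label{sec:segal}

In this section $Y\subset X$ is a non-empty compact connected semialgebraic set, $P\subset Y$ is a finite set, and $U=Y\setminus P$.

For a space $Z$, let $\Seg^m_d(Z)$ be the set of families $(V_z)_{z\in Z}$ of mutually orthogonal subspaces of $\CC^m$ with $\sum_z\dim V_z=d$. An orthonormal frame $(v_1,\dots,v_d)$ and points $z_1,\dots,z_d\in Z$ define such a family, in which $V_z$ is spanned by the $v_j$ with $z_j=z$. We give $\Seg^m_d(Z)$ the quotient topology. By the spectral theorem, $\Seg^d_d(\RR^k)$ is the space of $k$-tuples of commuting Hermitian $d\times d$ matrices, and $\Seg^d_d([0,\infty))$ is the cone of positive semidefinite ones.

Orthogonal projection attaches to $(V_y)\in\Seg^m_d(U)$ a surjection from $\cO_X^m$ onto the sum of the skyscraper sheaves $V_y$. This defines a continuous injection of spaces proper over $\Sym^dU$. Hence we get closed embeddings
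\begin{equation}\label{eq:zigzag}
\Seg^m_d(U)\ \subset\ Q_d(E\oplus\cO_X^m,U)\ \supset\ Q_d(E,U).
\end{equation}
For $m\geq d$ the fibers of $\Seg^m_d(Y)\to\Sym^dY$ are flag manifolds. Thus, as in Proposition~\ref{prop:pi1}, the space $\Seg^m_d(Y)$ is connected and has the same fundamental group as $\Sym^dY$.

\begin{lemma}\label{lem:segalvanishing}
If $P\neq\emptyset$, then $\Seg^m_d(U)$ is $d$-negligible for every local system.
\end{lemma}
\begin{proof}
Triangulate $Y$ so that $P$ consists of vertices. For each vertex $v\notin P$ choose an edge joining $v$ to a vertex which is closer to $P$ in the $1$-skeleton. The union of $v$ and the interior of this edge is homeomorphic to $[0,\infty)$. These half-open intervals, together with the remaining open simplices of positive dimension, partition $U$ into pieces $\sigma$. Order the intervals by distance from $P$, and after them the simplices by dimension. Then every initial union of pieces is closed in $U$.

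Put $V_\sigma=\bigoplus_{y\in\sigma}V_y$ and $d_\sigma=\dim V_\sigma$. The partial sums of the $d_\sigma$ are upper semicontinuous, so by Lemma~\ref{lem:negligible}\eqref{it:levels} we may fix all $d_\sigma$. Then the $V_\sigma$ vary continuously, so by Lemma~\ref{lem:negligible}\eqref{it:leray} we may fix them too. We are left with $\prod_\sigma\Seg^{d_\sigma}_{d_\sigma}(\sigma)$.

If $d_\sigma>0$ for a half-open interval $\sigma$, the corresponding factor is homeomorphic to a closed half-space. In this case the product is negligible in all degrees. Otherwise each non-trivial factor is a space of $k$-tuples of commuting Hermitian matrices, with $k\geq1$. Forget the last matrix in every factor. The fibers of this map are real vector spaces of dimension at least $\sum d_\sigma=d$, because a commuting family can be diagonalized. So the product is $d$-negligible.
\end{proof}

\begin{proposition}\label{prop:largerank}
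For $m\geq d$, the complement of $\Seg^m_d(U)$ in $Q_d(E\oplus\cO_X^m,U)$ is $2(m-d)$-negligible.
\end{proposition}
\begin{proof}
By Lemma~\ref{lem:negligible}\eqref{it:leray} we may restrict to the fiber over a cycle $\sum d_jy_j$. Let $F_j$ be the completed stalk of $E\oplus\cO_X^m$ at $y_j$. The embedding of the fibers factors as
\[
\{\text{orthogonal tuples}\}\subset\prod_j\Gr(d_j,m)\subset\prod_j\{K\in Q_{d_j}(F_j)\ |\ K\supset\mm F_j\}\subset\prod_jQ_{d_j}(F_j).
\]
These spaces are compact and the coefficients are constant. So it is enough to show that each inclusion has zero relative homology in degrees less than $2(m-d)$. For the last two inclusions this can be checked factor by factor, by the K\"unneth formula.

The orthogonal tuples are a deformation retract of the open set of linearly independent tuples of subspaces. The complement of this open set in the manifold $\prod_j\Gr(d_j,m)$ has complex codimension greater than $m-d$. The second inclusion is a product of standard inclusions of Grassmannians, and the added Schubert cells have complex dimension greater than $m-d$. For the third, apply Proposition~\ref{prop:strata} to $F'=\mm F_j$. On the complement we have $F'/K'\neq0$, while $K''$ is a vector space of dimension at least $m-d$. So the fibers of $\gr$ have dimension at least $m-d$.
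\end{proof}

\begin{corollary}\label{cor:largerank}
If $P\neq\emptyset$ and $m\geq2d$, then $Q_d(E\oplus\cO_X^m,U)$ is $d$-negligible.
\end{corollary}
\begin{proof}
Combine Lemma~\ref{lem:segalvanishing} with Proposition~\ref{prop:largerank}.
\end{proof}

Let $\Seg_d(Y)$ be the colimit of $\Seg^m_d(Y)$ over $m$. We use two results from topology.
\begin{itemize}
\item The space $\coprod_d\Seg_d(Y)$ underlies a special $\Gamma$-space, with addition given by orthogonal sum. Its group completion is $\Omega^\infty(Y_+\wedge\ku)$, naturally in $Y$. This is Segal's model of connective $K$-homology~\cite{Segal74,Segal77}; see also~\cite[\S6.3 and Appendix~B]{Schwede}.
\item For a homotopy commutative topological monoid $\coprod_{d\geq0}M_d$ with connected $M_d$, the map from the telescope of $M_0\to M_1\to\cdots$ to a component of the group completion is acyclic~\cite{MS,RW}.
\end{itemize}

\begin{proposition}\label{prop:segal}
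For $d\geq2$, the map $\Seg_d(Y)\to\Omega^\infty_d(Y_+\wedge\ku)$ is $d$-connected.
\end{proposition}
\begin{proof}
Fix $y\in Y$ and $m\geq d$. Embed $\Seg^m_d(Y)$ in $\Seg^{1+m}_{d+1}(Y)$ by adding the new coordinate line $\CC\varepsilon$ to $V_y$. The complement is given by $\varepsilon\notin V_y$. Stratify it by $k=\dim V_y$. The stratum is a locally trivial bundle over
\[
G_k=\{V\in\Gr(k,1+m)\ |\ \varepsilon\notin V\},
\]
with fiber $\Seg^{1+m-k}_{d+1-k}(Y\setminus\{y\})$. The fiber is $(d+1-k)$-negligible by Lemma~\ref{lem:segalvanishing}. The base is $2k$-negligible for every local system, since it maps to $\Gr(k,m)$ with fibers $\CC^k$. So the complement is $(d+1)$-negligible by Lemma~\ref{lem:negligible}.

For $d\geq2$ we have $\pi_1\Sym^dY=H_1(Y,\ZZ)$, compatibly with adding a point; see for example~\cite{KT}. Lemma~\ref{lem:whitehead} now shows that the stabilization map $\Seg_d(Y)\to\Seg_{d+1}(Y)$ is $d$-connected. The telescope of these maps has abelian fundamental group. Hence its acyclic map to a component of $\Omega^\infty(Y_+\wedge\ku)$ is a weak equivalence.
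\end{proof}

\section{Global vanishing and the stable homotopy type}\label{sec:global}

We keep the notation $Y$, $P$, $U=Y\setminus P$ of Section~\ref{sec:segal}. We prove the following two statements together. Their bounds depend only on $X$, $E$ and $n$.
\begin{enumerate}
\item[$A(n)$] There is an integer $\alpha_n$ such that $Q_d(E,U)$ is $n$-negligible for all $Y$, all \emph{non-empty} $P$ and all $d\geq\alpha_n$.
\item[$B(n)$] There is an integer $\beta_n$ such that $Q_d(E\oplus\cO_X^m,U)\setminus Q_d(E,U)$ is $n$-negligible for all $Y$, all $P$, all $m$ and all $d\geq\beta_n$.
\end{enumerate}

\begin{theorem}[global vanishing]\label{thm:global}
The statements $A(n)$ and $B(n)$ hold for all $n$.
\end{theorem}
\begin{proof}
The statement $A(0)$ is trivial. The statement $B(n+2)$ implies $A(n+1)$: take $m=2d$ and apply Corollary~\ref{cor:largerank} and Lemma~\ref{lem:negligible}\eqref{it:les}. It remains to show that $A(n)$ implies $B(n+2)$. We do this with
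\[
\beta_{n+2}=\alpha_n+(n+2)D_{n+2},
\]
where $D_{n+2}$ comes from Theorem~\ref{thm:vanishing}.

Let $d\geq\beta_{n+2}$ and fix a local system on $\Sym^dU$. To a point $G\subset E\oplus\cO_X^m$ of $Q_d(E\oplus\cO_X^m,U)$ attach the quotient $N=\cO_X^m/(G\cap\cO_X^m)$. The complement of $Q_d(E,U)$ is the locus where $N\neq0$. By Proposition~\ref{prop:strata}\eqref{it:semicont} and Lemma~\ref{lem:negligible}\eqref{it:levels},~\eqref{it:leray}, we may fix the quotient $\cO_X^m\to N$. The corresponding fiber is
\[
W=\{(K,\varphi)\in W_{d-\ell(N)}(E,N)\ |\ E/K\text{ is supported in }U\}.
\]
Let $\Sigma=\{x_1,\dots,x_k\}\subset U$ be the support of $N$. Every $K$ has non-zero stalks, so $\dim\Hom(K,N)\geq k$. If $k\geq n+2$, we are done. Assume that $k<n+2$.

The lengths $d_j=\ell((E/K)_{x_j})$ are upper semicontinuous on $W$, so we may fix them. Separating the parts of $E/K$ supported in $\Sigma$ and outside $\Sigma$ identifies the stratum with
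\begin{equation}\label{eq:product}
\prod_{j=1}^kW_{d_j}(\widehat E_{x_j},N_{x_j})\ \times\ Q_{d'}(E,U\setminus\Sigma),\qquad d'=d-\sum_j\bigl(d_j+\ell(N_{x_j})\bigr).
\end{equation}
On this product the local system is pulled back from $\Sym^{d'}(U\setminus\Sigma)$.

Suppose that $d_j+\ell(N_{x_j})>D_{n+2}$ for some $j$. The projection which forgets the $j$-th factor has $(n+2)$-negligible fibers by Theorem~\ref{thm:vanishing}. So~\eqref{eq:product} is $(n+2)$-negligible.

Otherwise $d'\geq\alpha_n$. Since $U\setminus\Sigma=Y\setminus(P\cup\Sigma)$ and $\Sigma\neq\emptyset$, the last factor is $n$-negligible by $A(n)$. The product of the first $k$ factors is $2$-negligible for all constant coefficients, because the projection which forgets $\varphi$ has non-zero complex vector spaces as fibers. Apply the second part of Lemma~\ref{lem:negligible}\eqref{it:leray} to the projection onto the first $k$ factors. It shows that~\eqref{eq:product} is $(n+2)$-negligible in this case too.
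\end{proof}

Now take $P=\emptyset$ in~\eqref{eq:zigzag}. For $m\geq d$ the three spaces are compact and connected, and each has the fundamental group of $\Sym^dY$. So all their local systems are pulled back from $\Sym^dY$, and Lemma~\ref{lem:whitehead} applies to both inclusions. Let $Q_d^\infty(Y)$ be the colimit of $Q_d(E\oplus\cO_X^m,Y)$ over $m$. By Proposition~\ref{prop:largerank}, the map $\Seg_d(Y)\to Q^\infty_d(Y)$ is a weak equivalence. We define $\kappa_d$, up to homotopy, as the composite
\begin{equation}\label{eq:kappa}
\kappa_d\colon Q_d(E,Y)\longrightarrow Q_d^\infty(Y)\xleftarrow{\ \simeq\ }\Seg_d(Y)\longrightarrow\Omega^\infty_d(Y_+\wedge\ku).
\end{equation}

\begin{theorem}\label{thm:compact}
Let $d\geq\max(\beta_{n+1},n,2)$. Then the map~\eqref{eq:kappa} is $n$-connected for every non-empty compact connected semialgebraic set $Y\subset X$.
\end{theorem}
\begin{proof}
The first arrow is $n$-connected by $B(n+1)$ and Lemma~\ref{lem:whitehead}. The last one is $d$-connected by Proposition~\ref{prop:segal}.
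\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Embed $X$ as a closed semialgebraic subset of a Euclidean space. Its intersections with large closed balls are deformation retracts of $X$, see~\cite[\S9.3]{BCR}. This gives an exhaustion of $X$ by compact connected semialgebraic sets $Y_1\subset Y_2\subset\cdots$. Every compact subset of $Q_d(E)$ lies in some $Q_d(E,Y_j)$. So $Q_d(E)$ is weakly equivalent to the homotopy colimit of these spaces. The diagram~\eqref{eq:kappa} is natural in $Y$, and its homotopy colimit defines $\kappa_d$ for $X$. The bound in Theorem~\ref{thm:compact} does not depend on $Y$, so it holds for $X$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:punctual}]
Shrink $X$ around $x$ so that Assumption~\ref{ass:global} holds. Apply Theorem~\ref{thm:compact} with $E=\cO_X$ and $Y=\{x\}$. The tautological bundle extends to $Q^\infty_d(Y)$ and restricts to the universal bundle on $\Seg_d(Y)=BU(d)$. Hence $\kappa_d$ is its classifying map to $BU$.
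\end{proof}

\section{Counting ideals}\label{sec:count}

Over a finite residue field $\FF_q$, a torsor under a module of length at least $r$ has cardinality divisible by $q^r$. This divisibility takes the place of negligibility.

\begin{proof}[Proof of Theorem~\ref{thm:count}]
We may assume that $R$ is complete. We use $Q_d$ and $W_d$ for the corresponding finite sets of submodules and of pairs. Fix $r$, and fix a test system of size $D$ for $E=R$. We claim that
\begin{equation}\label{eq:divisible}
q^r\ \text{ divides }\ |W_d(R,N)|\qquad\text{whenever $N\neq0$ and $d+\ell(N)>D+c$.}
\end{equation}
For $\ell(N)>c$ this follows from Lemma~\ref{lem:largeN}. Otherwise $d>D$ and Proposition~\ref{prop:structure} applies. Part~\eqref{it:A} gives $|W_S|\equiv|Z_{S,J}|\pmod{q^r}$. Part~\eqref{it:B} and inclusion--exclusion then give
\[
|W_S|\equiv\sum_{\emptyset\neq T\subset J}(-1)^{|T|+1}|W_{S\cup T}|\pmod{q^r}.
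\]
Start from $S=\emptyset$ and apply this with $J=I_0,\dots,I_{h-1}$ in turn. Modulo $q^r$, it expresses $|W_\emptyset|$ as an integer combination of numbers $|W_S|\equiv|Z_{S,I_h}|$ with $|S\setminus I_h|\geq h$. These are divisible by $q^r$ by part~\eqref{it:C}. This proves~\eqref{eq:divisible}.

Let $d>D+c$ and $m\geq d+r$, and put $F=R\oplus R^m$. Sort the submodules $G\in Q_d(F)$ by the quotient $N=R^m/(G\cap R^m)$. Those with $N=0$ are counted by $a_d(R)$. Those with a given $N\neq0$ form the set $W_{d-\ell(N)}(R,N)$. Hence $|Q_d(F)|\equiv a_d(R)\pmod{q^r}$ by~\eqref{eq:divisible}.

Next, sort the same submodules by $\gr G$ for $F'=\mm F$. If $G\not\supset\mm F$, the fiber of $\gr$ through $G$ is a torsor under a module of length at least $m+1-d$. The submodules containing $\mm F$ form a Grassmannian. Therefore
\[
a_d(R)\equiv\prod_{j=1}^d\frac{1-q^{m+1-d+j}}{1-q^j}\equiv\prod_{j=1}^d\frac1{1-q^j}\pmod{q^r}.
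\]
As $d>c\geq r$, the last product is congruent to the infinite one.
\end{proof}

We end by showing that one component of dimension at least two is not enough.

\begin{example}[a plane and a line]\label{ex:planeline}
Let $A=\FF_q[[x,y]]$ and $R=\FF_q[[x,y,z]]/(xz,yz)$, and let $\eta=\prod_{j\geq1}(1-q^j)^{-1}\in\ZZ_p$. For an ideal $K\subset A$ of colength $j\geq1$, let $\tau(K)$ be the dimension of the socle of $A/K$. The Hilbert--Burch resolution gives $\mu(K)=\tau(K)+1$. Put $u_j=\sum_Kq^{\tau(K)}$, where $K$ runs over these ideals. Counting nested pairs of ideals of colengths $j$ and $j+1$ in two ways, we get
\[
qu_j-a_j(A)=u_{j+1}-a_{j+1}(A).
\]
We have $u_1=q$ and $a_j(A)\to\eta$. Moreover $qu_j=|W_j(A,\FF_q)|\to0$ by~\eqref{eq:divisible}. Summing the recursion gives $\sum_{j\geq1}u_j=\eta/(1-q)-1$.

The maximal ideal of $R$ is $(x,y)\oplus(z)$. Sorting its submodules by $\gr$ for $F'=(x,y)$ gives $a_d(R)=1+\sum_{j=2}^du_j$. Hence
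\[
\lim_{d\to\infty}a_d(R)=\frac{\eta}{1-q}-q=1+q+4q^2+\cdots,
\]
which differs from $\eta=1+q+2q^2+\cdots$.
\end{example}

\end{document}
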